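\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\wt}[1]{{\widetilde{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lipschitz caloric capacity and time reversal]{Lipschitz caloric capacity: positive measures, time reversal, and the failure of semiadditivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lipschitz caloric capacity of Mateu, Prat and Tolsa is comparable to its version for positive measures, and that a set removable for regular $(1,1/2)$-Lipschitz solutions of the heat equation is removable for all $(1,1/2)$-Lipschitz solutions. We then construct, in every dimension, a compact set which is removable for the adjoint heat equation but not for the heat equation. This answers two questions of those authors in the negative. The same set shows that Lipschitz caloric capacity is not semiadditive.
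\end{abstract}

\maketitle

\section{Introduction}

Painlev\'e's problem asks for a description of the compact planar sets across which all bounded analytic functions extend. These are the sets of zero analytic capacity \cite{Ah}. Tolsa \cite{To1} proved that analytic capacity is comparable to a capacity defined by positive measures, and that it is semiadditive. Volberg \cite{Vo} obtained the corresponding theorems for Lipschitz harmonic capacity. In both settings, a compact set is non-removable exactly when it supports a non-zero measure, with the appropriate growth, for which the Cauchy or the Riesz transform is bounded in $L^2$.

Here we determine which of these facts remain true for the heat equation, in the framework of Mateu, Prat and Tolsa \cite{MPT}. The reduction to positive measures holds. Semiadditivity and the $L^2$ criterion both fail.

We first fix the terminology. Let $n\geq1$. Points of $\R^{n+1}$ are written $\bar x=(x,t)$, and $m$ is Lebesgue measure. The norm $|\bar x|_p=\max(|x|,|t|^{1/2})$ defines the parabolic distance, with open balls $B_p(\bar x,r)$, Hausdorff measure $\HH^{n+1}_p$ and Hausdorff content $\HH^{n+1}_{\infty,p}$. A parabolic cube $Q$ is the product of a cube in $\R^n$ of side $\ell(Q)$ and an interval of length $\ell(Q)^2$, and $\|\cdot\|_{*,p}$ is the BMO norm over such cubes. A function is $(1,1/2)$-Lipschitz if
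$$\|f\|_{\Lip}=\sup_{\bar x\neq\bar y}\frac{|f(\bar x)-f(\bar y)|}{|\bar x-\bar y|_p}<\infty.$$
It is regular $(1,1/2)$-Lipschitz if $\|\nabla_xf\|_\infty+\|\partial_t^{1/2}f\|_{*,p}<\infty$, which is a stronger condition.

Let $\Theta=\Delta-\partial_t$ and $\Theta^*=\Delta+\partial_t$. The heat kernel
$$W(x,t)=(4\pi t)^{-n/2}e^{-|x|^2/(4t)}\chi_{\{t>0\}}$$
is the fundamental solution of $H:=-\Theta$. With $K=\nabla_xW$, put
$$T\nu=K*\nu,\qquad T^*\nu(\bar x)=\int K(\bar y-\bar x)\,d\nu(\bar y).$$
The Lipschitz caloric capacity of a bounded set $E$ is
$$\gamma_\Theta(E)=\sup\big\{|\langle\nu,1\rangle|:\ \supp\nu\subset E,\ \|T\nu\|_\infty\leq1,\ \|\partial_t^{1/2}W*\nu\|_{*,p}\leq1\big\},$$
where $\nu$ runs over real distributions. Allowing only positive measures gives $\gamma_{\Theta,+}(E)$. The capacity of the adjoint equation is $\gamma_{\Theta^*}(E)=\gamma_\Theta(\iota E)$, where $\iota(x,t)=(x,-t)$. We also consider
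$$\gamma_{\Lip}(E)=\sup\big\{|\langle\nu,1\rangle|:\ \supp\nu\subset E,\ \|W*\nu\|_{\Lip}\leq1\big\}$$
and its version $\gamma_{\Lip,+}$ for positive measures. For a positive measure $\mu$, let
$$\GG(\mu)=\sup_{\bar x,\,r}\frac{\mu(B_p(\bar x,r))}{r^{n+1}},$$
and let $\Sigma(E)$ consist of the positive measures supported on $E$ with $\GG(\mu)\leq1$. Finally,
$$\wt\gamma_{\Theta,+}(E)=\sup\big\{\mu(E):\ \mu\in\Sigma(E),\ \|T\mu\|_\infty\leq1,\ \|T^*\mu\|_\infty\leq1\big\}.$$

A compact set $E$ is called Lipschitz caloric removable if, for each open $\Omega$, the functions that are regular $(1,1/2)$-Lipschitz in $\Omega$ and caloric in $\Omega\setminus E$ are caloric in $\Omega$. It is shown in \cite{MPT} that this is equivalent to $\gamma_\Theta(E)=0$, that
\begin{equation}\label{chain}
\wt\gamma_{\Theta,+}(E)\lesssim\gamma_{\Theta,+}(E)\leq\gamma_\Theta(E),
\end{equation}
and that $\wt\gamma_{\Theta,+}$ is characterized by the $L^2$ boundedness of $T$. Two problems are raised in the introduction of that paper. Does $\gamma_\Theta(E)>0$ imply $\wt\gamma_{\Theta,+}(E)>0$? Do $\Theta$ and $\Theta^*$ have the same removable sets?

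Since then, Hern\'andez \cite{He1}, \cite{He2} has extended the theory to fractional heat equations and has estimated the capacity of Cantor sets. For \emph{bounded} solutions of fractional heat equations, where the kernel is positive, Mart\'in-Ag\"uera and Prat \cite{MAP} have shown that the capacity equals its positive version, is invariant under time reversal, and is subadditive; see also \cite{HMP}. The local $Tb$ theorem of Merlo, Mourgoglou and Puliatti \cite{MMP} covers the kernel $K$, but it needs testing conditions for both $T$ and $T^*$. The geometric consequences of $L^2$ boundedness are studied in \cite{HJ}, \cite{Hf} and \cite{HHM}. To our knowledge the two problems above, the comparability of $\gamma_\Theta$ with $\gamma_{\Theta,+}$, and the semiadditivity of $\gamma_\Theta$ were all open.

Our results are as follows. In Section \ref{sec-maj} we replace a potential $W*\nu$ by its least non-negative supercaloric majorant. This produces a positive measure on the same set, without loss of mass or of smoothness. In Section \ref{sec-cap} we deduce that
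$$\gamma_\Theta(E)\approx\gamma_{\Theta,+}(E)\approx\gamma_{\Lip,+}(E)=\gamma_{\Lip}(E)$$
(Theorem \ref{teocomp}). So the second inequality in \eqref{chain} can be reversed. We also strengthen the removability theorem of \cite{MPT}: a compact set with $\gamma_\Theta(E)=0$ is removable for all $(1,1/2)$-Lipschitz caloric functions, with no BMO assumption (Theorem \ref{teorem}). Obstacle problems were used to study removable sets for H\"older continuous solutions by Kilpel\"ainen and Zhong \cite{KZ}; see \cite{BESS} for the parabolic case. The translation argument that controls the modulus of continuity of the majorant is also well known; see \cite{Si}, for instance.

Sections \ref{sec-lam} and \ref{sec-ex} show that the first inequality in \eqref{chain} cannot be reversed, even qualitatively. For every $n\geq1$ we construct a compact set $E$ with $0<\HH^{n+1}_p(E)<\infty$ and
$$\gamma_\Theta(E)>0,\qquad\gamma_{\Theta^*}(E)=\wt\gamma_{\Theta,+}(E)=0$$
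(Theorem \ref{teoex}). Hence both problems from \cite{MPT} have a negative answer. Moreover, $E$ is the union of two compact sets of arbitrarily small capacity $\gamma_\Theta$, and also the union of two Borel sets of zero capacity. Thus $\gamma_\Theta$ is not semiadditive. Since $\iota$ is an isometry, removability cannot be described by any condition invariant under the isometries of the parabolic distance. By contrast, analytic capacity is bilipschitz invariant up to constants \cite{To2}.

The construction rests on the following observation. Consider a horizontal slab with constant density, followed in time by a slab which has a small proportion $\ve$ of the mass and whose density oscillates in $x_1$. Only the second slab produces a field, of size $\ve$. For $T$ this field acts on the future, so it is felt only by the light slab and its variance is at most $\ve^3$. For $T^*$ it acts on the past, so it is felt by the heavy slab and its variance is of order $\ve^2$. Repeating this at many scales, we make $T^*\mu$ large while $T\mu$ hardly changes. The fact that odd kernels cancel on measures which are invariant under spatial translations underlies the examples of Hoffman and Jaye \cite{HJ}. Building a Cantor set from pieces which are almost invisible to an operator is in the spirit of Jaye and Nazarov \cite{JN}.

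Constants implicit in $\lesssim$ and $\approx$ depend only on $n$. Norms $\|\cdot\|_\infty$ and $\|\cdot\|_1$ refer to $m$, and $\|\mu\|$ is the total mass of $\mu$. We identify a function $f$ with the measure $fm$, and we write $T_1$, $T_1^*$ for the first components of $T$, $T^*$.

\section{Some preliminary estimates}

It is convenient to set
\begin{align*}
S(E)&=\sup\{\mu(E):\mu\in\Sigma(E),\ \|T\mu\|_\infty\leq1\},\\
S^*(E)&=\sup\{\mu(E):\mu\in\Sigma(E),\ \|T^*\mu\|_\infty\leq1\}.
\end{align*}
As $K$ is odd in $x$, we have $S^*(E)=S(\iota E)$. Directly from the definitions,
\begin{equation}\label{trivial}
S(E)\lesssim\HH^{n+1}_{\infty,p}(E),\qquad\wt\gamma_{\Theta,+}(E)\leq S^*(E).
\end{equation}
We will use the following known results. The numbering is that of the arXiv version of \cite{MPT}.
\begin{itemize}
\item[(A)] $\|f\|_{\Lip}\lesssim\|\nabla_xf\|_\infty+\|\partial_t^{1/2}f\|_{*,p}$. See \cite[Lemma 1]{Ho}, \cite[Theorem 7.4]{HoL} and \cite[Section 3]{MPT}.
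\item[(B)] $|K(\bar x)|\lesssim|\bar x|_p^{-n-1}$. For a compactly supported positive measure $\mu$, $|W*\mu(x,t)-W*\mu(x,s)|\lesssim\GG(\mu)|t-s|^{1/2}$. See \cite[Lemmas 2.1 and 4.2]{MPT}.
\item[(C)] $\gamma_{\Theta,+}(E)\approx S(E)$. Also, $\wt\gamma_{\Theta,+}(E)$ is comparable to the supremum of $\mu(E)$ over those $\mu\in\Sigma(E)$ for which the truncations of $f\mapsto T(f\mu)$ have norm at most $1$ in $L^2(\mu)$. See \cite[Theorem 5.5]{MPT}.
\item[(D)] A compact set $E$ is Lipschitz caloric removable if and only if $\gamma_\Theta(E)=0$. See \cite[Theorem 5.3]{MPT}.
\end{itemize}
We also use uniqueness for the Cauchy problem in the following form. If $v$ is bounded and vanishes for $t\leq t_0$, and $Hv$ is a bounded function or a compactly supported distribution, then
\begin{equation}\label{uniq}
v=W*Hv.
\end{equation}

\begin{lemma}\label{lembasic}
Let $f\in L^1(m)\cap L^\infty(m)$. Then $Tf$ and $T^*f$ are continuous, and
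\begin{equation}\label{interp}
\|Tf\|_\infty+\|T^*f\|_\infty+\GG(|f|m)\lesssim\|f\|_\infty^{\frac{n+1}{n+2}}\,\|f\|_1^{\frac1{n+2}}.
\end{equation}
For every finite measure $\sigma$,
\begin{equation}\label{dual}
\int T_1f\,d\sigma=\int f\,T_1^*\sigma\,dm,\qquad\int T_1^*f\,d\sigma=\int f\,T_1\sigma\,dm.
\end{equation}
If $f$ has compact support, then $\|W*f\|_{\Lip}<\infty$.
\end{lemma}

\begin{proof}
For all $\bar x$ and all $r>0$,
$$\int\frac{|f(\bar y)|}{|\bar x-\bar y|_p^{n+1}}\,dm(\bar y)\lesssim r\|f\|_\infty+r^{-n-1}\|f\|_1.$$
Taking $r^{n+2}=\|f\|_1/\|f\|_\infty$ gives \eqref{interp}. The same bound justifies Fubini's theorem in \eqref{dual}. Continuity follows from $K\in L^1_{loc}$ when $f$ has compact support, and then from \eqref{interp} in general. The last assertion follows from \eqref{interp} and from (B), applied to the positive and negative parts of $f$.
\end{proof}

\section{Supercaloric majorants}\label{sec-maj}

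This section is devoted to the following theorem.

\begin{theorem}\label{teomaj}
Let $\nu$ be a distribution supported on a compact set $E$, with $\|W*\nu\|_{\Lip}\leq1$. Then there is a positive measure $\mu$ supported on $E$ such that
$$\|W*\mu\|_{\Lip}\leq1,\qquad\mu(E)\geq|\langle\nu,1\rangle|,\qquad\GG(\mu)\lesssim1.$$
\end{theorem}

A continuous function $v$ on an open set is supercaloric if it has the following property. Whenever $D=B\times(t_1,t_2)$ is a cylinder with closure in that set, $h\in C(\overline D)$ is caloric in $D$, and $h\leq v$ on the parabolic boundary $\partial_pD$, then $h\leq v$ in $\overline D$. It is classical that this is equivalent to $Hv\geq0$ in the sense of distributions; see \cite{Wa} for the basic theory.

Changing the sign of $\nu$ if necessary, we assume that $\langle\nu,1\rangle\geq0$, and we put $u=W*\nu$. This function is continuous and caloric outside $E$. It is bounded, because all derivatives of $W$ are bounded away from the origin. Choose $t_0$ with $E\subset\{t>t_0+1\}$, so that $u=0$ for $t\leq t_0+1$. Let $\FF$ be the family of continuous supercaloric functions $v$ on $\R^{n+1}$ with $v\geq\max(u,0)$, and let
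$$U=\inf_{v\in\FF}v.$$

\begin{lemma}\label{lemU}
The function $U$ belongs to $\FF$, is bounded, and vanishes for $t\leq t_0$. Further, $\|U\|_{\Lip}\leq1$ and $U$ is caloric in $\R^{n+1}\setminus E$.
\end{lemma}

\begin{proof}
The family $\FF$ contains any smooth non-decreasing function of $t$ which equals $0$ for $t\leq t_0$ and $\|u\|_\infty$ for $t\geq t_0+1$. So $U$ is bounded and vanishes for $t\leq t_0$.

If $v\in\FF$ and $\bar z\in\R^{n+1}$, then $v(\cdot+\bar z)+|\bar z|_p\in\FF$, because $\|u\|_{\Lip}\leq1$. Taking the infimum over $v$, we get
$$U(\bar x)\leq U(\bar x+\bar z)+|\bar z|_p\quad\mbox{for all }\bar x,\bar z.$$
Thus $\|U\|_{\Lip}\leq1$, and in particular $U$ is continuous. The comparison property passes to infima, so $U\in\FF$.

Now let $D=B\times(t_1,t_2)$ be a cylinder with $\overline D\cap E=\varnothing$, and let $h$ be the caloric function in $D$ which equals $U$ on $\partial_pD$. Since $u$ is caloric near $\overline D$,
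$$\max(u,0)\leq h\leq U\quad\mbox{in }\overline D.$$
Put $w=U-h$ in $\overline D$ and $w=0$ elsewhere. Then $w\geq0$, and $w$ is continuous in $\{t<t_2\}$.

The function $U-w$ is supercaloric in $\{t<t_2\}$. Indeed, let $D'$ be a cylinder with closure in this half-space, and let $h'$ be caloric in $D'$ with $h'\leq U-w$ on $\partial_pD'$. Then $h'\leq U$ in $\overline{D'}$. Hence $h'\leq h$ on the parabolic boundary of $D\cap D'$, and so in all of $D\cap D'$. Therefore $h'\leq U-w$ in $\overline{D'}$.

Given $t_3<t_2$, take a smooth non-increasing $\chi:\R\to[0,1]$ which equals $1$ for $t\leq t_3$ and vanishes near $t_2$. The function $v=U-\chi(t)w$ is continuous on $\R^{n+1}$, satisfies $v\geq\max(u,0)$, and
$$Hv=(1-\chi)\,HU+\chi\,H(U-w)-\chi'w\geq0.$$
So $v\in\FF$ and $U\leq v$. This forces $w=0$ for $t\leq t_3$. As $t_3<t_2$ is arbitrary, $U=h$ in $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teomaj}]
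By Lemma \ref{lemU}, $\mu=HU$ is a positive measure supported on $E$, and $U=W*\mu$ by \eqref{uniq}. Choose $t$ larger than all the times occurring in $E$. Since $W(\cdot,s)$ has integral $1$ for $s>0$,
$$\mu(E)=\int_{\R^n}U(x,t)\,dx\geq\int_{\R^n}u(x,t)\,dx=\langle\nu,1\rangle.$$
Finally, let $\vphi\geq0$ be smooth, equal to $1$ on $B_p(\bar x,r)$ and supported in $B_p(\bar x,2r)$, with $|\Theta^*\vphi|\lesssim r^{-2}$. Then
$$\mu(B_p(\bar x,r))\leq\int\vphi\,d\mu=-\int(U-U(\bar x))\,\Theta^*\vphi\,dm\lesssim r\cdot r^{-2}\cdot r^{n+2}=r^{n+1}.\qedhere$$
\end{proof}

\section{Capacities and removable singularities}\label{sec-cap}

\begin{theorem}\label{teocomp}
For every bounded set $E\subset\R^{n+1}$ we have $\gamma_{\Lip}(E)=\gamma_{\Lip,+}(E)$ and
$$\gamma_\Theta(E)\approx\gamma_{\Theta,+}(E)\approx\gamma_{\Lip}(E)\approx S(E),\qquad\gamma_{\Theta^*}(E)\approx S^*(E).$$
\end{theorem}

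\begin{proof}
Apply Theorem \ref{teomaj} on the support of each distribution competing for $\gamma_{\Lip}(E)$. This gives $\gamma_{\Lip}(E)=\gamma_{\Lip,+}(E)$. The resulting measures satisfy $\|T\mu\|_\infty\leq1$ and $\GG(\mu)\lesssim1$, so it also gives $\gamma_{\Lip}(E)\lesssim S(E)$. By (A) and (C),
$$\gamma_\Theta(E)\lesssim\gamma_{\Lip}(E)\lesssim S(E)\approx\gamma_{\Theta,+}(E)\leq\gamma_\Theta(E).$$
The last assertion follows by applying this to $\iota E$.
\end{proof}

\begin{theorem}\label{teorem}
For a compact set $E\subset\R^{n+1}$, the following are equivalent:
\begin{itemize}
\item[(a)] $E$ is Lipschitz caloric removable.
\item[(b)] For every open set $\Omega$, each locally $(1,1/2)$-Lipschitz function on $\Omega$ which is caloric in $\Omega\setminus E$ is caloric in $\Omega$.
\item[(c)] There is no non-zero $\mu\in\Sigma(E)$ with $T\mu\in L^\infty(m)$.
\end{itemize}
\end{theorem}

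\begin{proof}
By (D) and Theorem \ref{teocomp}, both (a) and (c) are equivalent to $\gamma_{\Lip}(E)=0$. If $\gamma_{\Lip}(E)>0$, then some potential $W*\nu$ violates (b) with $\Omega=\R^{n+1}$.

Conversely, suppose that $f$ violates (b). Then $\nu=Hf$ is a non-zero distribution in $\Omega$, supported on $E\cap\Omega$. Choose $\vphi\in C_c^\infty(\Omega)$ with $\langle\nu,\vphi\rangle\neq0$. We have
$$H(\vphi f)=\vphi\nu+g,\qquad g=f\,H\vphi-2\nabla_x\vphi\cdot\nabla_xf,$$
and $g$ is bounded with compact support. By \eqref{uniq} and Lemma \ref{lembasic}, $W*(\vphi\nu)=\vphi f-W*g$ is $(1,1/2)$-Lipschitz. Since $\langle\vphi\nu,1\rangle\neq0$, we obtain $\gamma_{\Lip}(E)>0$.
\end{proof}

\begin{rem}
The argument of Section \ref{sec-maj} also works for the Laplacian in $\R^d$, $d\geq3$, with $C\min(1,|x|^{2-d})$ as the initial majorant and the masses compared at infinity. It shows that Lipschitz harmonic capacity equals its version for positive measures. Their comparability is due to Volberg \cite{Vo}. We will not use this.
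\end{rem}

\section{Lamination}\label{sec-lam}

In this section we describe one step of the construction. Let $v_n$ be the volume of the unit ball of $\R^n$. We call a measure $\mu=\rho\,m$ \emph{good} if $\rho\geq0$ is a bounded Borel function with compact support, continuous at $m$-a.e.\ point, and
$$\frac12<\|\mu\|<2,\qquad\GG(\mu)<10v_n.$$
Lebesgue measure on $[0,1]^{n+1}$ is good. We call $(\mu,g)$ a \emph{good pair} if, in addition, $g$ is a bounded Borel function which is continuous at $m$-a.e.\ point. To a good pair we associate the map
$$\Psi_{\mu,g}=\big(T\mu,\ T_1^*\mu,\ g,\ T_1(g\mu)\big):\R^{n+1}\to\R^n\times\R^3.$$

Next we introduce a model cell. Let $a=\chi_{[0,1)}$ and $b=\chi_{[1,2)}$, and for $h\in\{a,b\}$ put
$$h^\pm(s)=\int_0^\infty e^{-r}h(s\mp r)\,dr.$$
Given $0\leq\ve\leq1/2$, let
$$P(y,s)=(1-\ve)\,a(s)+\ve\,(1+\cos y)\,b(s).$$
We write $\EE$ for the integral over $(\R/2\pi\Z)\times[0,2)$ with respect to the probability measure $P(y,s)\frac{dy}{2\pi}\,ds$. On this space consider the functions
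\begin{align*}
\xi&=-\ve\sin y\;b^+(s),&\xi^*&=\ve\sin y\;b^-(s),\\
\vartheta&=\sin y\;a(s),&\zeta&=(1-\ve)\cos y\;a^+(s).
\end{align*}
All of them are bounded by $1$ in absolute value. With $c_0=1/100$, they satisfy
\begin{equation}\label{moments}
\EE\xi=\EE\xi^*=\EE\vartheta=0,\qquad\EE\xi^2\leq\ve^3,\qquad\EE(\xi^*)^2\geq c_0\ve^2,\qquad\EE\zeta\geq c_0\ve.
\end{equation}
Indeed, the three means vanish because $P$ is even in $y$. The function $b^+$ vanishes on $[0,1)$, and $\{s\geq1\}$ has probability $\ve$, so $\EE\xi^2\leq\ve^3$. Finally, $b^-$ on $[0,1)$ and $a^+$ on $[1,2)$ are at least $e^{-1}(1-e^{-1})>1/5$. Hence
$$\EE(\xi^*)^2\geq\frac{(1-\ve)\ve^2}2\int_0^1(b^-)^2\,ds\geq\frac{\ve^2}{100},\qquad\EE\zeta=\frac{(1-\ve)\ve}2\int_1^2a^+\,ds\geq\frac\ve{20}.$$

Given also $0\leq\beta\leq1$, for $c,\lambda\in\R$ we define a function of $(y,s)$ by
$$D(c,\lambda)=\big(\lambda\xi e_1,\ \lambda\xi^*,\ \beta\vartheta,\ \lambda(c\,\xi+\beta\zeta)\big).$$
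Our aim is to prove the next two lemmas. The first says that, in distribution, we may add the increment $D(g,1)$ to $\Psi_{\mu,g}$ on any open set.

\begin{lemma}\label{lemstep}
Let $(\mu,g)$ be a good pair, $V\subset\R^{n+1}$ an open set, $0\leq\ve\leq1/2$, $0\leq\beta\leq1$ and $\eta>0$. Let $\Phi:\R^{n+1}\times\R^{n+3}\to\R$ be continuous. Then there is a good pair $(\mu',g')$ with $\supp\mu'\subset\supp\mu$ such that
\begin{equation}\label{stepsup}
|T\mu'-T\mu|\leq\ve\chi_V+\eta,\qquad|T^*\mu'-T^*\mu|\leq\ve\chi_V+\eta\qquad\mbox{in }\R^{n+1},
\end{equation}
and $\int\Phi(\bar x,\Psi_{\mu',g'})\,d\mu'$ differs by at most $\eta$ from
\begin{equation}\label{steplaw}
\int_{V^c}\Phi(\bar x,\Psi_{\mu,g})\,d\mu+\int_V\EE\,\Phi\big(\bar x,\Psi_{\mu,g}+D(g,1)\big)\,d\mu.
\end{equation}
\end{lemma}

The second converts smallness in measure into smallness in Hausdorff content.

\begin{lemma}\label{lemconc}
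Let $\mu$ be a good measure, $\vphi\geq0$ a continuous function and $\eta>0$. Then there is a good measure $\mu'$ with $\supp\mu'\subset\supp\mu$ and $\|T\mu'-T\mu\|_\infty\leq\eta$, whose support is covered by finitely many closed parabolic cubes $Q_i$ with $\ell(Q_i)\leq\eta$ and
$$\sum_i\ell(Q_i)^{n+1}\max_{Q_i}\vphi\leq2^n\int\vphi\,d\mu+\eta.$$
\end{lemma}

We begin with a single box $R=B\times I$, where $B\subset\R^n$ is a closed cube and $I$ is a compact interval. Let $\psi\in C_c^\infty(\operatorname{int}B)$ with $0\leq\psi\leq1$, let $\rho_R>0$ and $g_R\in\R$, and set $\mu_R=\rho_R\,\psi(x)\chi_I(t)\,m$. Split $I$ into $N$ intervals of length $\tau=|I|/N$, with left endpoints $t_k$, and put
$$\ell=\rho_R\,\tau,\qquad y=x_1/\ell.$$
We take $N$ so large that $2\ell^2<\tau$. The sets $B\times[t_k,t_k+2\ell^2)$ are called the slabs of $R$, and on the $k$-th slab we write $s=(t-t_k)/\ell^2$. For $h\in\{a,b\}$, let
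$$h_N(t)=\sum_kh\Big(\frac{t-t_k}{\ell^2}\Big),\qquad h_N^\pm(t)=\int_0^\infty e^{-r}h_N(t\mp\ell^2r)\,dr.$$
These functions take values in $[0,1]$, and
\begin{equation}\label{ode}
\pm\ell^2(h_N^\pm)'+h_N^\pm=h_N,\qquad\int h_N^\pm\,dt=N\ell^2=\rho_R|I|\,\ell.
\end{equation}
Moreover,
\begin{equation}\label{tails}
h_N^\pm(t)\leq e^{-\dist(t,I)/\ell^2}\ \mbox{ for all }t,\qquad|h_N^\pm(t)-h^\pm(s)|\leq e^{2-\tau/\ell^2}\ \mbox{ on each slab}.
\end{equation}
Note that $\ell\to0$ and $\tau/\ell^2\to\infty$ as $N\to\infty$. We define
\begin{align*}
\mu_R^N&=\ell^{-1}\psi(x)\big[(1-\ve)\,a_N(t)+\ve(1+\cos y)\,b_N(t)\big]\,m,\\
g_R^N&=g_R+\beta\sin y\;a_N(t).
\end{align*}
So $\mu_R^N$ is carried by the slabs, where its density is $\ell^{-1}\psi(x)P(y,s)$.

\begin{lemma}\label{lembox}
As $N\to\infty$, with all the other data fixed, the following holds.
\begin{itemize}
\item[(a)] Uniformly in $\R^{n+1}$,
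\begin{align*}
T\mu_R^N&=T\mu_R-\ve\,\psi\sin y\;b_N^+\,e_1+o(1),\\
T^*\mu_R^N&=T^*\mu_R+\ve\,\psi\sin y\;b_N^-\,e_1+o(1),\\
T_1(g_R^N\mu_R^N)&=g_R\,T_1\mu_R^N+\beta(1-\ve)\,\psi\cos y\;a_N^++o(1).
\end{align*}
\item[(b)] If $F(\bar x,y,s)$ is a bounded Borel function on $R\times(\R/2\pi\Z)\times[0,2)$ which is continuous in $(\bar x,y)$ for each $s$, then
$$\int F(\bar x,y,s)\,d\mu_R^N\to\int\EE F(\bar x,\cdot,\cdot)\,d\mu_R.$$
\item[(c)] $\mu_R^N(B_p(\bar x,r))\leq4v_n(r^{n+1}+\rho_Rr^{n+2})$ for all $\bar x$ and $r$. Also, $\mu_R^N(B_p(\bar x,r))-\mu_R(B_p(\bar x,r))\to0$ uniformly in $\bar x$ and $r$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $h\in\{a,b\}$. The function $\ell^{-1}h_N-\rho_R\chi_I$ has integral zero on each $[t_k,t_k+\tau]$. So it has a primitive $G$ which vanishes outside $I$ and satisfies $|G|\leq\ell$. Since $H(\psi G)=\psi G'-G\Delta\psi$, \eqref{uniq} gives
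$$T(\psi G')=G\,\nabla\psi+T(G\Delta\psi).$$
This tends to $0$ uniformly, by \eqref{interp}. That is,
\begin{equation}\label{flat}
T(\ell^{-1}\psi h_N)=T\mu_R+o(1).
\end{equation}
Next let $v=\ell\,\psi\,e^{iy}h_N^+$. By \eqref{ode},
$$\ell^{-1}\psi\,e^{iy}h_N=Hv+f,\qquad f=(\ell\Delta\psi+2i\,\partial_1\psi)\,e^{iy}h_N^+.$$
Here $\|f\|_\infty=O(1)$ and $\|f\|_1=O(\ell)$, so $\|Tf\|_\infty\to0$ by \eqref{interp}. Thus, by \eqref{uniq},
\begin{equation}\label{osc}
T(\ell^{-1}\psi\,e^{iy}h_N)=\nabla_xv+Tf=i\,\psi\,e^{iy}h_N^+\,e_1+o(1).
\end{equation}
Now $T^*$ is convolution with $-\nabla_x(W\circ\iota)$, and $W\circ\iota$ is the fundamental solution of $-\partial_t-\Delta$. So the same computations give \eqref{flat} with $T^*$ in place of $T$, and
$$T^*(\ell^{-1}\psi\,e^{iy}h_N)=-i\,\psi\,e^{iy}h_N^-\,e_1+o(1).$$
Taking real parts, with $h=b$, we get the first two formulas in (a). The third follows from the imaginary part of \eqref{osc} with $h=a$, because
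$$g_R^N\mu_R^N=g_R\,\mu_R^N+\beta(1-\ve)\,\ell^{-1}\psi\sin y\;a_N\,m.$$

(b) Substituting $t=t_k+\ell^2s$ on each slab, the integral becomes
$$\int_0^2\bigg[\sum_k\rho_R\tau\int_BF\big((x,t_k+\ell^2s),x_1/\ell,s\big)\,P(x_1/\ell,s)\,\psi(x)\,dx\bigg]\,ds.$$
For fixed $s$, the bracket is a Riemann sum in time of integrals with a fast periodic variable. By uniform continuity it converges to
$$\int\!\!\int_0^{2\pi}F(\bar x,y,s)P(y,s)\,\frac{dy}{2\pi}\,d\mu_R(\bar x).$$
Dominated convergence in $s$ gives (b).

(c) Since $P\leq1$, the density of $\mu_R^N$ is at most $1/\ell$. So for $r\leq\ell$ the ball has measure at most $2v_nr^{n+2}/\ell\leq2v_nr^{n+1}$. If $r>\ell$, the ball meets at most $2r^2/\tau+2$ slabs, and each contributes at most $2\ell v_nr^n$. This proves the first estimate.

For the second, write the ball as $B'\times I'$. For $h\in\{a,b\}$, the integral of $\ell^{-1}h_N-\rho_R\chi_I$ over $I'$ is at most $2\ell$ in absolute value. Integration by parts in $x_1$ shows that $\int_{B'}\psi\cos(x_1/\ell)\,dx=O(\ell)$, uniformly in $B'$. As $\int\ell^{-1}b_N\,dt=\rho_R|I|$, the two measures of the ball differ by $O(\ell)$.
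\end{proof}

\begin{proof}[Proof of Lemma \ref{lemstep}]
Write $\mu=\rho\,m$. We first approximate $\mu$ by a sum of measures of the form $\mu_R$. For $j\geq1$, consider the closed Euclidean dyadic cubes $\widehat R$ of side $2^{-j}$ with $\inf_{\widehat R}\rho>0$. They are contained in $\supp\mu$. In the interior of each one choose a closed cube $R=B_R\times I_R$ and a function $\psi_R\in C_c^\infty(\operatorname{int}B_R)$, with $0\leq\psi_R\leq1$, such that $\psi_R(x)\chi_{I_R}(t)=1$ on $\widehat R$ except for a set of measure at most $2^{-j}m(\widehat R)$. The cubes $R$ are pairwise disjoint. Let $\rho_R$ and $g_R$ be the values of $\rho$ and $g$ at the center of $R$, and put
$$\mu_j=\sum_R\mu_R=\rho_j\,m,\qquad g_j=\sum_Rg_R\chi_R,\qquad\psi_j=\sum_R\psi_R\chi_{I_R},\qquad V_j=\bigcup_{R\subset V}R.$$

We use the a.e.\ continuity of $\rho$ and $g$, the openness of $V$, and the Borel--Cantelli lemma. They show that $\rho_j\to\rho$ a.e., and that $g_j\to g$, $\psi_j\to1$ and $\chi_{V_j}\to\chi_V$ a.e.\ on $\{\rho>0\}$. All these functions are uniformly bounded and supported in $\supp\mu$. So, by \eqref{interp},
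\begin{equation}\label{approx}
T\mu_j\to T\mu,\qquad T^*\mu_j\to T^*\mu,\qquad T_1(g_j\mu_j)\to T_1(g\mu)\qquad\mbox{uniformly},
\end{equation}
and $\mu_j$ is good for large $j$. By dominated convergence, the quantity
\begin{equation}\label{lawj}
\int_{V_j^c}\Phi(\bar x,\Psi_{\mu_j,g_j})\,d\mu_j+\int_{V_j}\EE\,\Phi\big(\bar x,\Psi_{\mu_j,g_j}+D(g_j,\psi_j)\big)\,d\mu_j
\end{equation}
tends to \eqref{steplaw}. Fix $j$ such that $\mu_j$ is good and the errors in this convergence and in \eqref{approx} are less than $\eta/2$.

In each cube $R\subset V$, replace $(\mu_R,g_R)$ by $(\mu_R^N,g_R^N)$, and leave the other cubes unchanged. Call the result $(\mu^N,g^N)$. Clearly $\supp\mu^N\subset\supp\mu$.

We check that $(\mu^N,g^N)$ is a good pair for large $N$. By Lemma \ref{lembox}(b), $\|\mu^N\|\to\|\mu_j\|$. Choose $r_0>0$ such that $r_0\max_R\rho_R\leq1$ and no ball of radius $r_0$ meets two of the cubes $R$. By Lemma \ref{lembox}(c), the ratio $\mu^N(B_p(\bar x,r))/r^{n+1}$ is at most $8v_n$ for $r\leq r_0$. For $r>r_0$ it is at most $\GG(\mu_j)+o(1)$, uniformly. So $\GG(\mu^N)<10v_n$ for large $N$.

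Choose pairwise disjoint neighborhoods of the cubes $R$, contained in $V$ whenever $R\subset V$. By \eqref{tails}, the oscillating terms in Lemma \ref{lembox}(a) that come from $R$ tend to $0$ uniformly outside the neighborhood of $R$. Hence
$$|T\mu^N-T\mu_j|\leq\ve\chi_V+o(1),\qquad|T^*\mu^N-T^*\mu_j|\leq\ve\chi_V+o(1),$$
which gives \eqref{stepsup} for large $N$. By Lemma \ref{lembox}(a) and \eqref{tails} again, we have uniformly
$$\Psi_{\mu^N,g^N}=\begin{cases}\Psi_{\mu_j,g_j}+D(g_R,\psi_R(x))(y,s)+o(1)&\mbox{on the slabs of each }R\subset V,\\ \Psi_{\mu_j,g_j}+o(1)&\mbox{on the other cubes }R.\end{cases}$$
The map $\Psi_{\mu_j,g_j}$ is continuous on each $R$, and $\Phi$ is uniformly continuous on bounded sets. So Lemma \ref{lembox}(b) shows that $\int\Phi(\bar x,\Psi_{\mu^N,g^N})\,d\mu^N$ tends to \eqref{lawj}. We take $(\mu',g')=(\mu^N,g^N)$ with $N$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemconc}]
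We use the preceding construction with $\ve=\beta=0$ and $V=\R^{n+1}$. By dominated convergence, $\sum_R\rho_R\,m(R)\max_R\vphi\to\int\vphi\,d\mu$ as $j\to\infty$. So we can choose $j$ such that, in addition,
$$2^n\sum_R\rho_R\,m(R)\max_R\vphi\leq2^n\int\vphi\,d\mu+\eta/2.$$
The support of $\mu_R^N$ lies in the $N$ sets $B_R\times[t_k,t_k+\ell^2]$. For large $N$, each of them is covered by at most $2^n|B_R|\ell^{-n}$ parabolic cubes of side $\ell$ which meet $R$. The contribution of these cubes to the sum in the lemma is at most
$$2^nN\ell\,|B_R|\,\big(\max_R\vphi+o(1)\big)=2^n\rho_R\,m(R)\big(\max_R\vphi+o(1)\big).$$
Thus $\mu'=\mu^N$ has the required properties for large $N$.
\end{proof}

\section{The existence of sets removable in only one direction of time}\label{sec-ex}

\begin{theorem}\label{teoex}
For every $n\geq1$ there is a compact set $E\subset[0,1]^{n+1}$, with $0<\HH^{n+1}_p(E)<\infty$, which has the following properties.
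\begin{itemize}
\item[(a)] $\gamma_\Theta(E)>0$, while $\gamma_{\Theta^*}(E)=\wt\gamma_{\Theta,+}(E)=0$. In particular, $E$ is Lipschitz removable for the adjoint heat equation and not for the heat equation.
\item[(b)] For every $\delta>0$, $E$ is the union of two compact sets, each of capacity $\gamma_\Theta$ at most $\delta$.
\item[(c)] There is a Borel set $E_0\subset E$ such that $\HH^{n+1}_p(E_0)=0$ and $\gamma_\Theta(E_0)=\gamma_\Theta(E\setminus E_0)=0$.
\end{itemize}
\end{theorem}

The proof needs two lemmas. In both we are given a good measure $\mu$ and $0<\delta<1$. Starting from $(\mu_0,g_0)=(\mu,0)$, we obtain $(\mu_{k+1},g_{k+1})$ from $(\mu_k,g_k)$ by Lemma \ref{lemstep}, with an open set $V_k$ and with $\ve\leq\delta/8$, $\beta$, $\eta$, $\Phi$ independent of $k$. We write
$$X_k=T\mu_k-T\mu,\qquad Y_k=T_1^*\mu_k,\qquad Z_k=T_1(g_k\mu_k).$$
These functions are continuous. We will always have $V_k\subset\{|X_k|<\delta/4\}$. Then \eqref{stepsup} and induction give $|X_k|\leq\delta/4+\ve+k\eta$, and so
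\begin{equation}\label{Xsup}
\|X_k\|_\infty\leq\delta/2\qquad\mbox{if }k\eta\leq\ve.
\end{equation}

\begin{lemma}\label{lemadj}
Let $\mu$ be a good measure and $0<\delta<1$. There is a good measure $\mu'$ such that $\supp\mu'\subset\supp\mu$, $\|T\mu'-T\mu\|_\infty\leq\delta$, and
$$S^*(\supp\mu')\lesssim\delta.$$
\end{lemma}

\begin{proof}
We look for a function $g_k$ which is small in $L^1(\mu_k)$ and satisfies $Z_k\geq1/2$ on most of the mass. Let $A=\delta^{-4}$ and
$$V_k=\{|X_k|<\delta/4,\ Z_k<1/2\},\qquad J_k=\int\big[(1-Z_k)^2+Ag_k^2+A|X_k|^2\big]\,d\mu_k.$$
We take as $\Phi$ the integrand of $J_k$, viewed as a function of $\bar x$ and $\Psi_{\mu_k,g_k}$. Note that $J_0=\|\mu\|<2$.

At a point of $V_k$, adding $D(g_k,1)$ and taking $\EE$ changes the integrand by
$$-2(1-Z_k)\beta\,\EE\zeta+\EE(g_k\xi+\beta\zeta)^2+A\beta^2\,\EE\vartheta^2+A\,\EE\xi^2.$$
By \eqref{moments} and $1-Z_k>1/2$, this is at most
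$$-c_0\beta\ve+(A+2)\beta^2+(A+2g_k^2)\,\ve^3.$$
Choose $\beta=c_0\ve/(2A+4)$. The first two terms then add up to $-\theta\ve^2$, with $\theta=c_0^2/(4A+8)$. If $J_k<2$, then $\int g_k^2\,d\mu_k<2$, and Lemma \ref{lemstep} gives
$$J_{k+1}\leq J_k-\theta\ve^2\mu_k(V_k)+(2A+4)\,\ve^3+\eta.$$
Now we fix
$$\ve=\min\Big(\frac\delta8,\frac{\theta\delta^2}{8A+16}\Big),\qquad\kappa=\frac{\theta\delta^2\ve^2}2,$$
an integer $k_0>2/\kappa$, and $\eta=\min(\kappa/2,\ve/k_0)$. As long as $\mu_k(V_k)>\delta^2$, we get $J_{k+1}\leq J_k-\kappa$. Since $J_k\geq0$, there is a first index $k<k_0$ with $\mu_k(V_k)\leq\delta^2$. For this index $J_k<2$ and \eqref{Xsup} holds.

From $J_k<2$ we deduce
$$\int|g_k|\,d\mu_k\leq2\delta^2,\qquad\mu_k(\{|X_k|\geq\delta/4\})\leq32\delta^2.$$
Therefore $\mu_k(\{Z_k<1/2\})\leq33\delta^2$. The continuous function $\vphi=\max(1/2-Z_k,0)$ satisfies $\vphi\leq|1-Z_k|\,\chi_{\{Z_k<1/2\}}$. So $\int\vphi\,d\mu_k\lesssim\delta$, by the Cauchy--Schwarz inequality.

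Let $\mu'$ and the cubes $Q_i$ be given by Lemma \ref{lemconc} for $\mu_k$ and $\vphi$, with error $\delta/2$. Then $\|T\mu'-T\mu\|_\infty\leq\delta$. Let $\sigma\in\Sigma(\supp\mu')$ satisfy $\|T^*\sigma\|_\infty\leq1$. Since $\sigma(Q_i)\lesssim\ell(Q_i)^{n+1}$, we have $\int\vphi\,d\sigma\lesssim\delta$. Using $1/2\leq Z_k+\vphi$ and \eqref{dual}, we conclude that
$$\frac{\|\sigma\|}2\leq\int Z_k\,d\sigma+\int\vphi\,d\sigma=\int g_k\,T_1^*\sigma\,d\mu_k+\int\vphi\,d\sigma\lesssim\delta.\qedhere$$
\end{proof}

\begin{lemma}\label{lemsplit}
Let $\mu$ be a good measure and $0<\delta<1$. There is a good measure $\mu'$ such that $\supp\mu'\subset\supp\mu$, $\|T\mu'-T\mu\|_\infty\leq\delta$, and $\supp\mu'=F\cup G$, where $F$ and $G$ are compact sets with
$$S(F)\lesssim\delta,\qquad\HH^{n+1}_{\infty,p}(G)\lesssim\delta.$$
\end{lemma}

\begin{proof}
This time we make $Y_k$ large and positive on most of the mass. We take $\beta=0$ and
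$$L=\delta^{-1}+\|T\mu\|_\infty+\|T^*\mu\|_\infty,\qquad M=L/\delta,\qquad A=M^2/\delta^3.$$
Let
$$V_k=\{|X_k|<\delta/4,\ -M<Y_k<L\},\qquad J_k=\int\big[Y_k^2-A|X_k|^2\big]\,d\mu_k,$$
and let $\Phi$ be the integrand of $J_k$. Note that $J_0\geq0$. With $\ve=\min(\delta/8,c_0/(2A))$, Lemma \ref{lemstep} and \eqref{moments} give
$$J_{k+1}\geq J_k+(c_0\ve^2-A\ve^3)\,\mu_k(V_k)-\eta\geq J_k+\frac{c_0\ve^2}2\,\mu_k(V_k)-\eta.$$
Fix $\kappa=c_0\ve^2\delta/4$, an integer $k_0>8M^2/\kappa$, and $\eta=\min(\kappa,\ve/k_0)$. The induction which proved \eqref{Xsup} also shows that $-M-2\ve\leq Y_k\leq L+2\ve$ for $k\leq k_0$. So, for these $k$,
\begin{equation}\label{Ysup}
-2M\leq Y_k\leq2L,\qquad J_k\leq\int Y_k^2\,d\mu_k\leq8M^2.
\end{equation}
As long as $\mu_k(V_k)>\delta$, we have $J_{k+1}\geq J_k+\kappa$. Hence there is a first index $k<k_0$ with $\mu_k(V_k)\leq\delta$, and for this index $J_k\geq0$.

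It follows from $J_k\geq0$ and \eqref{Ysup} that $\int|X_k|^2\,d\mu_k\leq8\delta^3$. Thus
$$\mu_k(\{|X_k|\geq\delta/4\})\leq128\delta.$$
By \eqref{dual} and \eqref{Xsup},
$$\int Y_k\,d\mu_k=\int T_1\mu_k\,d\mu_k\geq-2L.$$
So the non-negative function $2L-Y_k$ has integral at most $6L$, and
$$\mu_k(\{Y_k\leq-M\})\leq6L/M=6\delta.$$
Together with $\mu_k(V_k)\leq\delta$, these estimates give $\mu_k(\{Y_k<L\})\leq135\delta$.

Take a continuous function $0\leq\vphi\leq1$ which equals $1$ on $\{Y_k\leq L/2\}$ and vanishes on $\{Y_k\geq L\}$. Then $\int\vphi\,d\mu_k\lesssim\delta$. Let $\mu'$ be given by Lemma \ref{lemconc} for $\mu_k$ and $\vphi$, with error $\delta/2$. Then $\|T\mu'-T\mu\|_\infty\leq\delta$. Put
$$F=\supp\mu'\cap\{Y_k\geq L/2\},\qquad G=\supp\mu'\cap\{Y_k\leq L/2\}.$$
Every cube $Q_i$ which meets $G$ has $\max_{Q_i}\vphi=1$, so $\HH^{n+1}_{\infty,p}(G)\lesssim\delta$. If $\sigma\in\Sigma(F)$ and $\|T\sigma\|_\infty\leq1$, then by \eqref{dual},
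$$\frac L2\,\|\sigma\|\leq\int T_1^*\mu_k\,d\sigma=\int T_1\sigma\,d\mu_k\leq2.$$
Therefore $S(F)\leq4/L\leq4\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoex}]
Let $\nu_0$ be Lebesgue measure on $[0,1]^{n+1}$. For $j\geq1$, we obtain a good measure $\nu_j$ from $\nu_{j-1}$ in three steps. We apply Lemma \ref{lemadj} and then Lemma \ref{lemsplit}, both with $\delta=2^{-j}$, and finally Lemma \ref{lemconc} with $\vphi\equiv1$ and $\eta=2^{-j}$. The supports decrease at every step. We define
$$E=\bigcap_{j\geq0}\supp\nu_j.$$
The first step gives $S^*(E)\lesssim2^{-j}$ for all $j$, so that $S^*(E)=0$. The second gives compact sets $F_j$, $G_j$ with
\begin{equation}\label{FG}
E=F_j\cup G_j,\qquad S(F_j)\lesssim2^{-j},\qquad\HH^{n+1}_{\infty,p}(G_j)\lesssim2^{-j}.
\end{equation}
The third gives coverings of $E$ by cubes of side at most $2^{-j}$ with $\sum_i\ell(Q_i)^{n+1}\lesssim1$. Hence $\HH^{n+1}_p(E)<\infty$.

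Let $\mu$ be a weak limit of a subsequence of $\{\nu_j\}$. It is supported on $E$, and it satisfies $\|\mu\|\geq1/2$ and $\GG(\mu)\leq10v_n$. Along this subsequence $T\nu_j\to T\mu$ in the sense of distributions. Since
$$\|T\nu_j\|_\infty\leq\|T\nu_0\|_\infty+3\sum_{i\geq1}2^{-i}\lesssim1,$$
we get $\|T\mu\|_\infty\lesssim1$. Thus $S(E)\gtrsim1$, and $\HH^{n+1}_p(E)>0$ by \eqref{trivial}.

Now (a) follows from Theorem \ref{teocomp}, \eqref{trivial}, and (D) applied to $E$ and $\iota E$. Statement (b) follows from \eqref{FG}, \eqref{trivial} and Theorem \ref{teocomp}.

To prove (c), let
$$A_i=\bigcap_{j\geq i}F_j,\qquad E_0=E\setminus\bigcup_{i\geq1}A_i.$$
For every $i$ we have $E_0\subset\bigcup_{j\geq i}G_j$. So $\HH^{n+1}_{\infty,p}(E_0)=0$, which implies $\HH^{n+1}_p(E_0)=0$ and $\gamma_\Theta(E_0)=0$. Each $A_i$ is compact with $S(A_i)=0$, so it satisfies the conditions of Theorem \ref{teorem}.

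Suppose that $\gamma_\Theta(E\setminus E_0)>0$. Then there is a distribution $\nu\neq0$, with compact support contained in $\bigcup_iA_i$, such that $\|W*\nu\|_{\Lip}<\infty$. By Baire's theorem, there are an open set $\Omega$ and an index $i$ with
$$\varnothing\neq\Omega\cap\supp\nu\subset A_i.$$
The function $W*\nu$ is caloric in $\Omega\setminus A_i$, and hence in $\Omega$, by Theorem \ref{teorem}(b). So $\nu$ vanishes in $\Omega$, which is a contradiction.
\end{proof}

\begin{rem}
By (C), the non-removable set $E$ supports no non-zero measure $\mu\in\Sigma(E)$ for which $T$ is bounded in $L^2(\mu)$. Subsets of positive $\HH^{n+1}_p$ measure of a regular Lip$(1,1/2)$ graph have $\wt\gamma_{\Theta,+}>0$ (see \cite[Section 1 and Example 5.6]{MPT}). So $E$ meets every such graph in a null set, and it is parabolic purely unrectifiable in the sense proposed in \cite{MPT}. The product measures in \cite{HJ} already show that $L^2$ boundedness does not imply parabolic uniform rectifiability; for $E$, non-removability holds without $L^2$ boundedness. We do not know whether a set satisfying Theorem \ref{teoex}(a) can be Ahlfors regular.
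\end{rem}

\begin{thebibliography}{BESS}

\bibitem[Ah]{Ah} L. V. Ahlfors. {\em Bounded analytic functions.} Duke Math. J. 14 (1947), 1--11.

\bibitem[BESS]{BESS} M. Borowski, T. Elenius, L. Sch\"atzler and D. Stolnicki. {\em Carleson-type removability for $p$-parabolic equations.} arXiv:2512.15277.

\bibitem[He1]{He1} J. Hern\'andez. {\em Removable singularities for Lipschitz fractional caloric functions in time varying domains.} arXiv:2412.18402.

\bibitem[He2]{He2} J. Hern\'andez. {\em The fractional Lipschitz caloric capacity of Cantor sets.} arXiv:2506.00712.

\bibitem[HMP]{HMP} J. Hern\'andez, J. Mateu and L. Prat. {\em On the semi-additivity of the $1/2$-symmetric caloric capacity.} arXiv:2405.01195.

\bibitem[Hf]{Hf} J. Hoffman. {\em Riesz transform bounds imply parabolic uniform rectifiability of graphs.} arXiv:2610.32534.

\bibitem[HHM]{HHM} J. Hoffman, M. Hyde and M. Mourgoglou. {\em Parabolic Reifenberg parametrizations and corona decompositions, with applications to singular integrals.} arXiv:2610.42142.

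\bibitem[HJ]{HJ} J. Hoffman and B. Jaye. {\em On singular integrals and quantitative rectifiability in parabolic space and the Heisenberg group.} arXiv:2510.26934.

\bibitem[Ho]{Ho} S. Hofmann. {\em A characterization of commutators of parabolic singular integrals.} Fourier analysis and partial differential equations (Miraflores de la Sierra, 1992), 195--210, CRC, Boca Raton, 1995.

\bibitem[HoL]{HoL} S. Hofmann and J. Lewis. {\em $L^2$ solvability and representation by caloric layer potentials in time-varying domains.} Ann. of Math. (2) 144 (1996), 349--420.

\bibitem[JN]{JN} B. Jaye and F. Nazarov. {\em Three revolutions in the kernel are worse than one.} Int. Math. Res. Not. (2018), 7305--7317.

\bibitem[KZ]{KZ} T. Kilpel\"ainen and X. Zhong. {\em Removable sets for continuous solutions of quasilinear elliptic equations.} Proc. Amer. Math. Soc. 130 (2002), 1681--1688.

\bibitem[MAP]{MAP} \`A. Mart\'in-Ag\"uera and L. Prat. {\em Fractional caloric capacities: equality and subadditivity.} arXiv:2612.16295.

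\bibitem[MPT]{MPT} J. Mateu, L. Prat and X. Tolsa. {\em Removable singularities for Lipschitz caloric functions in time varying domains.} Rev. Mat. Iberoam. 38 (2022), 547--588. arXiv:2005.03397.

\bibitem[MMP]{MMP} A. Merlo, M. Mourgoglou and C. Puliatti. {\em Local $Tb$ theorems with applications to the Neumann problem and caloric measure.} arXiv:2610.40135.

\bibitem[Si]{Si} L. Silvestre. {\em Regularity of the obstacle problem for a fractional power of the Laplace operator.} Comm. Pure Appl. Math. 60 (2007), 67--112.

\bibitem[To1]{To1} X. Tolsa. {\em Painlev\'e's problem and the semiadditivity of analytic capacity.} Acta Math. 190 (2003), 105--149.

\bibitem[To2]{To2} X. Tolsa. {\em Bilipschitz maps, analytic capacity, and the Cauchy integral.} Ann. of Math. (2) 162 (2005), 1243--1304.

\bibitem[Vo]{Vo} A. Volberg. {\em Calder\'on-Zygmund capacities and operators on nonhomogeneous spaces.} CBMS Regional Conference Series in Mathematics 100, Amer. Math. Soc., 2003.

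\bibitem[Wa]{Wa} N. A. Watson. {\em Introduction to heat potential theory.} Mathematical Surveys and Monographs 182, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
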